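\documentclass[10pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thmno}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{recall}[lemma]{Recollection}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}[1]{\mathbf{E}_{#1}}
\newcommand{\BP}[1]{\mathrm{BP}\langle{#1}\rangle}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cK}{\mathscr{K}}
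\newcommand{\cO}{\mathscr{O}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\map}{map}

\title[$\TP$, $\BP{n}$, and Tate blueshift]{Topological periodic homology, truncated Brown-Peterson spectra, and Tate blueshift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homotopy types of $\TC^-$ and $\TP$ of an $\E{3}$-form of $\BP{n-1}$, relative to Ravenel's spectrum $X(p^n)$. Devalapurkar computed their homotopy groups, and conjectured that $\TP$ is a product of shifts of $\BP{n}^{tS^1}$. We prove this at all primes and heights, by constructing an $S^1$-equivariant map out of $\BP{n}$. We disprove his accompanying conjecture that the relative $\THH$ is an equivariant $\BP{n}$-module. As applications, we prove the conjecture of Davis-Johnson-Klippenstein-Mahowald-Wegmann that $\BP{n}^{t\Z/p}$ is a product of shifts of $\BP{n-1}$, and we show that $\TC(\BP{n-1})$ is built from finitely many shifts of $\BP{n}$.
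\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

Let $p$ be a prime and let $n\geq 1$. All spectra will be implicitly $p$-completed. B\"okstedt periodicity has an equivariant refinement: there is an $S^1$-equivariant map $\Z_p\to\THH(\FF_p)$ which induces an equivalence on Tate constructions \cite[Section IV.4]{NS}. Devalapurkar \cite{Dev} proposed a version of this at every height, in which $\FF_p$, $\Z_p$, and the sphere are replaced by $\BP{n-1}$, $\BP{n}$, and the Thom spectrum $X(p^n)$ over $\Omega\mathrm{SU}(p^n)$.

As in \cite{Dev}, we take $\BP{n-1}$ to be an $\E{3}$-$\MU$-algebra form in the sense of Hahn-Wilson \cite{HW}. For a spectrum $Z$, write $Z[B\Delta_n]=\prod_y\Sigma^{|y|}Z$. Here $y$ runs over the monomials in variables $y_i$ of degree $2i$, where $1<i<p^n$ and $i$ is not a power of $p$. When $Z$ is bounded below, this product is also a direct sum.

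The main theorem of \cite[Theorem 2.2.4(a)]{Dev} identifies the spectrum $\THH(\BP{n-1}/X(p^n))$ nonequivariantly, and computes the homotopy groups of its fixed points and Tate constructions. For instance, it gives an isomorphism
$$\pi_*\TP(\BP{n-1}/X(p^n))\cong\pi_*\BP{n}^{tS^1}[B\Delta_n].$$
This led to \cite[Conjecture 2.2.18]{Dev}, which makes two predictions. The first is that the isomorphisms for the Tate constructions lift to equivalences of spectra. The second is that $\THH(\BP{n-1}/X(p^n))$ is an $S^1$-equivariant $\BP{n}$-module. Our main result proves the first prediction in a stronger form, and also identifies $\TC^-$.

\begin{thmno}[Theorem \ref{main}]
Give $\BP{n}$ the trivial $S^1$-action. There is an $S^1$-equivariant map
$$g:\BP{n}[B\Delta_n]\to\THH(\BP{n-1}/X(p^n))$$
which induces equivalences
\begin{align*}
\BP{n}^{tS^1}[B\Delta_n]&\simeq\TP(\BP{n-1}/X(p^n)),\\
\BP{n}^{t\Z/m}[B\Delta_n]&\simeq\THH(\BP{n-1}/X(p^n))^{t\Z/m}\qquad(m\geq1).
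\end{align*}
The latter respect the residual circle actions. There is also an equivalence
$$\TC^-(\BP{n-1}/X(p^n))\simeq\Big(\prod_{a\geq1}\Sigma^{-2a}\BP{n}\times\prod_{j\geq0}\Sigma^{2jp^n}\BP{n}\Big)[B\Delta_n].$$
\end{thmno}

The second prediction is false. The map $g$ is forced to be nonzero on $v_n^p$, and this has the following consequences.

\begin{thmno}[Theorem \ref{no-module}]
For every $p$ and $n\geq 1$, there is no $S^1$-equivariant $\BP{n}$-module structure on $\THH(\BP{n-1}/X(p^n))$ in which some choice of the generator $v_n$ annihilates the unit. If $p=2$ and $n\leq3$, there is no $S^1$-equivariant $\BP{n}$-module structure at all.
\end{thmno}

We give two applications whose statements do not involve $X(p^n)$. The first is \cite[Conjecture 1.2]{DJKMW}. It was proved for $n=1$ and $n=2$ in \cite{DM,DJKMW}. For general $n$, Ando-Morava-Sadofsky \cite{AMS} proved it on homotopy groups, along with a periodic analogue.

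\begin{thmno}[Theorem \ref{blueshift}]
There is an equivalence $\BP{n}^{t\Z/p}\simeq\prod_{k\in\Z}\Sigma^{2k}\BP{n-1}$.
\end{thmno}

The second application combines our main result with Angelini-Knoll's calculation of syntomic cohomology \cite{AK}.

\begin{thmno}[Theorem \ref{tc}]
The spectrum $\TC(\BP{n-1})$ has a finite filtration with $2^{n+1}+n2^{n-1}(p-1)$ graded pieces, each of which is a shift of $\BP{n}$. Consequently, $K(\BP{n-1})$ lies in the thick subcategory generated by $\BP{n}$.
\end{thmno}

\begin{remark}
Hahn-Wilson proved that $K(\BP{n-1})$ has fp-type $n$. This example led them to conjecture that every spectrum of fp-type $n$ lies in the thick subcategory generated by $\BP{n}$; see \cite{LP}, where the case $n=1$ is proved. Counterexamples for $n=2$ are announced in \cite{OAI}. Theorem \ref{tc} shows that the conjecture does hold, at every height, for the example which motivated it.
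\end{remark}

\subsection{Some complements}

Our starting point is the method of Adams-Priddy \cite{AP} and Angeltveit-Lind \cite{AL}, who show that $\BP{n}$ is determined by its cohomology. Their obstruction groups are groups $\Ext^{s,t}$ over an exterior algebra, which vanish when $t-s$ is odd and at least $-1$. This range is too small for a Tate construction, which involves shifts of $\BP{n}$ in both directions. For $n=1$, a partial splitting is extracted from it in \cite[Remark 2.2.19]{Dev}.

We prove that these groups vanish whenever $t+s$ is odd and at least $-1$ (Proposition \ref{vanishing}). It follows that $\BP{n}^{tS^1}$ can be recognized from homology (Theorem \ref{rigidity}). The cyclotomic Frobenius then allows us to pass from $\TP$ to $\TC^-$, which produces the map $g$. The homology calculation we use goes back to Bruner-Rognes \cite{BR} and appears in \cite{Dev}. Our use of even cells follows \cite{HRW,Pst}. At height one, a closely related multiplicative result is the identification of $\THH(\Z_p)$ in terms of the image of $J$ by Devalapurkar-Raksit \cite{DR}.

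All of our equivalences are additive. Outside the cases $p=2$, $n\leq3$, we do not decide whether the summands indexed by $B\Delta_n$ allow an equivariant $\BP{n}$-module structure in which $v_n$ acts nontrivially on the unit.

\section{Calculation of $\THH$}

\subsection{Review of $\THH(\BP{n-1})$}

\begin{notation}
Fix $\E{3}$-$\MU$-algebra forms $R$ of $\BP{n-1}$ and $B$ of $\BP{n}$. They exist by \cite{HW}, and their underlying $p$-complete spectra are independent of the forms by \cite[Theorem A]{AL}. Choose generators $v_i\in\pi_*\mathrm{BP}\subseteq\pi_*\MU$ such that $v_n$ maps to zero in $\pi_*R$. Put $v_0=p$, $I_k=(v_0,\dots,v_{k-1})$, and $I=I_{n+1}$. Let $\hbar\in\pi_{-2}\MU^{hS^1}$ be the complex orientation.

Homology has $\FF_p$-coefficients, and all group actions are Borel. An $S^1$-action on $Z$ defines a map $\sigma:\Sigma Z\to Z$, which is null if the action is trivial. It induces a differential on $\H_*Z$. We write $\H^\sigma(Z)$ for the homology of this differential, which is a comodule over the dual Steenrod algebra $\cA_*$.
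\end{notation}

\begin{recall}\label{steenrod}
Let $\xi_k,\tau_k\in\cA_*$ denote the conjugates of Milnor's generators. At $p=2$, these symbols stand for $\zeta_k^2$ and $\zeta_{k+1}$. The subalgebra $\H_*\BP{m}\subseteq\cA_*$ is the free $\FF_p[\xi_1,\xi_2,\dots]$-module on the squarefree monomials in the $\tau_k$ with $k>m$. The coproduct satisfies
\begin{equation}\label{coproduct}
\psi(\tau_k)=1\otimes\tau_k+\sum_{i=0}^k\tau_i\otimes\xi_{k-i}^{p^i}.
\end{equation}
Up to sign, the Milnor primitive $Q_i$ therefore acts by the derivation with $Q_i\xi_k=0$ and $Q_i\tau_k=\xi_{k-i}^{p^i}$. We write $\cE(m)=\Lambda(Q_0,\dots,Q_m)$ and $N=\H_*B$.

The primitives of $N$ are spanned by $1$. Hence \emph{a comodule endomorphism of $N$ which is nonzero in degree zero is an isomorphism}: its kernel has no primitives, and $N$ has finite type.
\end{recall}

\begin{recall}\label{ar}
By \cite[Proposition 5.10 and Theorem 5.12]{AR}, there is an isomorphism of rings
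$$\H_*\THH(R)\cong\H_*R\otimes\Lambda(\lambda_1,\dots,\lambda_n)\otimes\FF_p[\theta],$$
where $\lambda_k=\sigma\xi_k$ and $\theta=\sigma\tau_n$. The operator $\sigma$ is a derivation, with $\sigma\xi_k=0$ for $k>n$ and $\sigma\tau_k=\theta^{p^{k-n}}$ for $k\geq n$. Likewise, $\H_*\THH(\FF_p)=\cA_*[\mu]$ with $\sigma\tau_k=\mu^{p^k}$, where $\mu$ is the B\"okstedt generator.
\end{recall}

\begin{recall}\label{hw}
By \cite[Theorems E and F]{HW}, the ring $\pi_*\THH(R/\MU)$ is polynomial over $\pi_*R$ on generators $\sigma^2v_n,w_1,w_2,\dots$ of positive even degree. The class $v_n\in\pi_*\TC^-(R/\MU)$ is detected by $\hbar\cdot\sigma^2v_n$.

The Hurewicz image of $\sigma^2v_n$ is a unit multiple of $\theta$. Indeed, $\sigma^2v_n$ is obtained by applying $\sigma$ to a lift of $v_n$ to the cofiber of $\MU\to R$. Since $v_n$ vanishes in $\H_*\MU$, the Hurewicz image of this lift comes from $\H_{2p^n-1}R=\FF_p\tau_n$. It is nonzero because $\sigma^2v_n$ belongs to an $R$-basis. We rescale $v_n$ by a unit and write $\theta$ for $\sigma^2v_n$ as well.
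\end{recall}

\subsection{An equivariant splitting}

The following module plays the role of $\THH(R/T(n))$, where $T(n)$ is Ravenel's summand of $X(p^n)$. Its definition does not need an $\E{2}$-structure on $T(n)$.

\begin{construction}\label{def-M}
Since $\THH(R/\MU)$ is even, each $w_i$ lifts to $\pi_*\TC^-(R/\MU)$. Choose such lifts, and form the equivariant $\THH(R/\MU)$-module
$$M=\THH(R/\MU)/(w_1,w_2,\dots).$$
It is an equivariant module over both $\THH(R)$ and $\MU$, and $\pi_*M=\pi_*R[\theta]$. Thus $\H_*M=\H_*R[\theta]$, with $\theta$ primitive. The classes $\lambda_k$ vanish in $\H_*\THH(R/\MU)$, because $\xi_k$ lifts to $\H_*\MU$. It follows that
$$\H_*M=\H_*\THH(R)/(\lambda_1,\dots,\lambda_n),$$
compatibly with $\sigma$.
\end{construction}

\begin{lemma}\label{sigma-M}
There is an isomorphism of comodules $\H^\sigma(M)\cong N$.
\end{lemma}
\begin{proof}
For $k>n$, the class $\tau_k'=\tau_k-\tau_n\theta^{p^{k-n}-1}$ is a cycle. Let $N'$ be the $\FF_p[\xi_1,\xi_2,\dots]$-span of the squarefree monomials in these classes. As a complex, $\H_*M$ is the tensor product of $N'$, with zero differential, and $\FF_p[\theta]\{1,\tau_n\}$, whose homology is $\FF_p$. Hence $\H^\sigma(M)\cong N'$. The comodule map $\H_*M\to\H_*R$ which kills $\theta$ vanishes on boundaries and sends $\tau_k'$ to $\tau_k$. It therefore identifies $\H^\sigma(M)$ with $N\subseteq\H_*R$.
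\end{proof}

\begin{lemma}\label{extend}
Let $Z$ be an equivariant $\THH(R)$-module whose homotopy is even. For every $z\in\pi_dZ$, there is an equivariant $\THH(R)$-linear map $\Sigma^dM\to Z$ sending $1$ to $z$.
\end{lemma}
\begin{proof}
The K\"unneth spectral sequence for $\FF_p\otimes_{\THH(R)}M$ has $E^2$-page
$$\Tor^{\H_*\THH(R)}(\FF_p,\H_*M)=\Tor^{\Lambda(\lambda_1,\dots,\lambda_n)}(\FF_p,\FF_p),$$
which lies in even total degrees. Thus $M$ is obtained from $\THH(R)$ by attaching even-dimensional $\THH(R)$-module cells. Induction over these cells shows that $\map_{\THH(R)}(M,Z)$ is even, and that its homotopy surjects onto $\pi_*Z$. Its homotopy fixed point spectral sequence then collapses, so every class lifts to an equivariant map.
\end{proof}

If $A$ is a framed $\E{2}$-ring with an $\E{2}$-map to $\MU$, then $\THH(R/A)=\THH(R)\otimes_{\THH(A)}A$ is an equivariant $\THH(R)$-module. This applies to $A=X(m)$; see \cite{DHLSW}.

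\begin{prop}\label{splitting}
Let $A$ be one of the following:
\begin{enumerate}
\item $X(m)$, where $p^n\leq m\leq\infty$;
\item a connective $\E{\infty}$-ring with an $\E{\infty}$-map to $\MU$ which is surjective on homology, such that $\H_*A$ is a polynomial algebra of finite type on generators of positive even degree.
\end{enumerate}
Then $\THH(R/A)$ is equivariantly a direct sum of nonnegative even shifts of $M$, with finitely many in each degree. For $A=X(p^n)$, it is $M[B\Delta_n]$.
\end{prop}
\begin{proof}
Let $b_j$ be polynomial generators of $\H_*A$. We have $\H_*\THH(A)=\H_*A\otimes\Lambda(\sigma b_j)$. In case (b), this follows from the B\"okstedt spectral sequence, together with the relation $(\sigma b)^2=\sigma Q^{|b|+1}b=0$ at $p=2$. Case (a) follows, because the B\"okstedt spectral sequence for $X(m)$ injects into the one for $\MU$.

Write $Z=\THH(R/A)$. Since $\FF_p\otimes\THH(R)$ is an $\E{2}$-ring, $\theta$ acts naturally on $\FF_p\otimes_RZ'$ for every $\THH(R)$-module $Z'$. We obtain an $\FF_p[\theta]$-linear spectral sequence
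$$\Tor^{\H_*\THH(A)}\big(\Lambda(\lambda_1,\dots,\lambda_n)[\theta],\H_*A\big)\Rightarrow\pi_*(\FF_p\otimes_RZ).$$
The image of $\H_*A$ in $\H_*R$ lies in $\FF_p[\xi_1,\xi_2,\dots]$ and contains $\xi_1,\dots,\xi_n$. After a linear change of generators, $n$ of the classes $\sigma b_j$ therefore act on $\Lambda(\lambda_1,\dots,\lambda_n)[\theta]$ as $\lambda_1,\dots,\lambda_n$, and the rest act as zero. So the $E^2$-page is the tensor product of $\FF_p[\theta]$ with a divided power algebra, which has a generator of degree $|b_j|+2$ for each remaining $b_j$. This is even, so the spectral sequence collapses, and $\pi_*(\FF_p\otimes_RZ)$ is even and free over $\FF_p[\theta]$.

In particular, $Z$ is a free $R$-module on even generators. Lift an $\FF_p[\theta]$-basis of $\pi_*(\FF_p\otimes_RZ)$ to classes $z\in\pi_*Z$. Lemma \ref{extend} gives an equivariant map $\bigoplus_z\Sigma^{|z|}M\to Z$. It becomes an equivalence after applying $\FF_p\otimes_R-$, so it is an equivalence. For $X(p^n)$, the generators $b_j$ have degree $2j$ with $1\leq j<p^n$, and those with $j=p^k-1$ account for the $\lambda_k$. This gives the stated degrees.
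\end{proof}

\section{Rigidity of $\BP{n}^{tS^1}$}

\subsection{A vanishing line}

Let $S=\FF_p[u_0,\dots,u_n]$ with $|u_i|=2p^i$, and place the graded dual $N^\vee$ in nonpositive degrees. Consider the complex
$$C=S\otimes N^\vee,\qquad d=\sum_{i=0}^nu_iQ_i.$$
It computes $\Ext_{\cE(n)}(N,\FF_p)$, graded so that $\Ext^{s,t}$ lies in degree $t+s$.

\begin{prop}\label{vanishing}
The cohomology of $C$ vanishes in odd degrees greater than $-\sum_{i=0}^n(2p^i-1)$. In particular, it vanishes in odd degrees $\geq-1$.
\end{prop}

We will prove this by comparing $C$ with the cohomology of vector bundles on the punctured affine space $U=\mathrm{Spec}(S)\setminus\{0\}$.

\begin{notation}
By Recollection \ref{steenrod}, the complex $\cK=S\otimes N$ with differential $\sum u_iQ_i$ is the Koszul complex of the elements
$$f_j=\sum_{i=0}^nu_i\xi_{j-i}^{p^i}\in S[\xi_1,\xi_2,\dots],\qquad j>n.$$
We use three further gradings. The first is the familiar weight grading, which is also used in \cite{AL}.
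$$\begin{array}{c|ccc}
&u_i&\xi_j&\tau_j\\\hline
\text{weight}&0&p^j&p^j\\
\text{order}&p^i&-1&0\\
\text{length}&0&0&1
\end{array}$$
The differential preserves weight and order, and lowers length by one. The part $\cK_w$ of weight $w$ is a bounded complex of finite free $S$-modules. Up to signs, $C$ is the sum of the complexes $C_w=\Hom_S(\cK_w,S)$. An element of $C_w^\ell$ of order $D$ has degree
\begin{equation}\label{degree}
2D-2w+\ell.
\end{equation}
In this subsection, sheaves on $U$ are graded by order. Put $\kappa=\sum_{i=0}^np^i$. Since $n\geq1$, we have $\H^0(U,\cO)=S$. The only other nonzero cohomology group is $\H^n(U,\cO)$, which lies in orders $\leq-\kappa$.
\end{notation}

\begin{definition}
A graded vector bundle $V$ on $U$ is \emph{$b$-bounded} if it has a resolution $\cdots\to F_1\to F_0\to V\to0$, possibly infinite, in which each $F_i$ is free on finitely many generators of order $\leq b$.
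\end{definition}

Let $T^a(V)$ be the part of degree $a$ in the truncated symmetric algebra $\Sym(V)/(x^p\mid x\in V)$. It is a vector bundle, and its formation commutes with base change.

\begin{lemma}\label{bounded}
Let $V$ be $b$-bounded and let $V'$ be $b'$-bounded.
\begin{enumerate}
\item For $j\geq1$, the group $\H^j(U,V)$ lies in orders $\leq b-\kappa$.
\item The bundle $V\otimes V'$ is $(b+b')$-bounded.
\item The bundles $\Lambda^aV$ and $T^a(V^\vee)^\vee$ are $ab$-bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the groups vanish if $j>n$. The kernel $V_1$ of $F_0\to V$ is again $b$-bounded. The claim follows by descending induction on $j$, using the exact sequence $\H^j(U,F_0)\to\H^j(U,V)\to\H^{j+1}(U,V_1)$. For (b), tensor the resolutions.

For (c), let $\Gamma$ be either of the two functors. Use the Dold-Kan correspondence to turn $F_\bullet$ into a simplicial resolution, whose terms are finite sums of the $F_i$. Over an affine open set, its augmentation to $V$ is a simplicial homotopy equivalence, since $V$ is projective there. Applying $\Gamma$ termwise therefore gives a resolution of $\Gamma(V)$. Its terms are free on generators of order $\leq ab$.
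\end{proof}

\begin{lemma}\label{bundle}
Over $U$, the complex $\cK_w$ is a resolution of a vector bundle $W_w$. For $j\geq1$, the group $\H^j(U,W_w^\vee)$ lies in orders $\leq w-\kappa$.
\end{lemma}
\begin{proof}
At a point of $U$, let $i$ be the least index with $u_i\neq0$. Then $f_j$ is a nonzero multiple of $\xi_{j-i}^{p^i}$ plus terms in earlier variables. Hence the $f_j$ form a regular sequence over the residue field. Every fiber of $\cK_w$ is thus exact in positive length, which proves the first claim. We have
$$W:=\bigoplus_wW_w=\cO[\xi_1,\xi_2,\dots]/(f_j\mid j>n).$$

For $k\geq1$, let $L_k$ be the free $\cO$-module on the elements $e_j=\xi_j^{p^{k-j}}$ with $1\leq j\leq k$. Let $P_k$ be its quotient by the elements
$$f_j^{p^{k-j}}=\sum_{i=0}^nu_i^{p^{k-j}}e_{j-i},\qquad n<j\leq k.$$
These are linearly independent at each point of $U$, by the same triangularity as above. So $P_k$ is a vector bundle of rank $r=\min(k,n)$. The generators $e_j$ have order $-p^{k-j}$, and the relations have order zero. Therefore $P_k$ is $0$-bounded, and $\det P_k$ is free on a generator of order $-(p^k-1)/(p-1)$. The isomorphism
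$$P_k^\vee\cong\Lambda^{r-1}P_k\otimes(\det P_k)^{-1}$$
and Lemma \ref{bounded} now show that $P_k^\vee$ is $p^k$-bounded.

Taking $p$th powers defines Frobenius-semilinear maps $\phi:P_k\to P_{k+1}$. Comparing generators and relations gives
$$W=\Sym\Big(\bigoplus_{k\geq1}P_k\Big)\Big/\big(x^p-\phi(x)\big).$$
Locally, it suffices to impose these relations for $x$ in a basis. Their leading terms $x^p$ are pairwise coprime, so the monomials with all exponents less than $p$ form a local basis of $W$. Filtering by symmetric degree therefore gives a finite filtration of $W_w$ whose graded pieces are sums of the bundles
$$\bigotimes_kT^{a_k}(P_k),\qquad\sum_ka_kp^k=w.$$
The dual of each of these is $w$-bounded, by Lemma \ref{bounded}(b) and (c). Now apply Lemma \ref{bounded}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
Over $U$, the complex $C_w$ is quasi-isomorphic to $W_w^\vee$. Its hypercohomology spectral sequence has only the rows $0$ and $n$. Hence the kernel of
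$$\H^\ell(C_w)\to\H^\ell(U,W_w^\vee)$$
is a subquotient of $\H^n(U,C_w^{\ell-n-1})$.

Consider a nonzero class in $\H^\ell(C_w)$ of order $D$ and odd degree. By \eqref{degree}, $\ell$ is odd, so $\ell\geq1$. If $\ell\leq n$, the kernel vanishes, and Lemma \ref{bundle} gives $D\leq w-\kappa$. If $\ell>n$, the target vanishes. The generators of $C_w^{q}$ are dual to monomials of weight $w$ and length $q$. Such a monomial has at most $w-q$ factors $\xi_j$, so these generators have order $\leq w-q$. In this case, we get $D\leq w-(\ell-n-1)-\kappa$. In both cases,
$$2D-2w+\ell\leq n+1-2\kappa=-\sum_{i=0}^n(2p^i-1),$$
as required.
\end{proof}

\subsection{Recognizing the Tate construction}

Call an $S^1$-equivariant map a \emph{Tate equivalence} if it induces an equivalence on $(-)^{tG}$ for every closed subgroup $G\subseteq S^1$.

\begin{lemma}\label{tate-criterion}
A map $f:Z\to Z'$ of bounded-below $S^1$-spectra which induces an isomorphism on $\H^\sigma$ is a Tate equivalence.
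\end{lemma}
\begin{proof}
Let $Y$ be a connective spectrum with trivial action. The first differential in the Tate spectral sequence for $(\FF_p\otimes Y\otimes Z)^{tS^1}$ is $\hbar\sigma$, so the next page is $\H_*Y\otimes\H^\sigma(Z)[\hbar^{\pm1}]$. By the comparison theorem \cite[Theorem 7.2]{Boa}, the map $(\FF_p\otimes Y\otimes f)^{tS^1}$ is an equivalence. For $\Z$-modules with $S^1$-action, we have $(-)^{t\Z/m}\simeq(-)^{tS^1}/m$ by \cite[Lemma IV.4.12]{NS}. Thus $\FF_p\otimes Y\otimes f$ is a Tate equivalence.

The spectra $Z$ and $Z'$ are the limits of their canonical Adams towers, and $f$ induces maps of the above form on the layers. The stages of these towers are uniformly bounded below. Since $BG$ has finite skeleta, the functor $(-)^{tG}$ commutes with their limits.
\end{proof}

We next adjoin the fractions $v_i/\hbar$ to $B$. The result is an $S^1$-spectrum whose underlying spectrum is a sum of shifts of $\FF_p$, but which has the same Tate constructions as $B$.

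\begin{construction}\label{Btilde}
For $0\leq i\leq n$, give $\MU[u_i]=\bigoplus_{j\geq0}\Sigma^{2jp^i}\MU$ the trivial action. Let $D_i$ be the cofiber of the equivariant $\MU$-linear map
$$\hbar u_i-v_i:\Sigma^{2p^i-2}\MU[u_i]\to\MU[u_i].$$
Define $\widetilde B=B\otimes_\MU D_0\otimes_\MU\cdots\otimes_\MU D_n$. It receives an equivariant map from $B$.
\end{construction}

\begin{lemma}\label{sigma-Btilde}
The underlying spectrum of $\widetilde B$ is $\FF_p[u_0,\dots,u_n]$. After rescaling the $u_i$ by units, $\sigma$ acts on it by $\sum_iu_iQ_i$. The map $B\to\widetilde B$ induces an isomorphism on $\H^\sigma$.
\end{lemma}
\begin{proof}
The class $\hbar$ is null on a point and restricts to a generator on $\mathbf{C}P^1$. Hence $D_i$ has underlying module $(\MU/v_i)[u_i]$, and $\sigma$ acts on it by $\pm u_i\beta_i$, where $\beta_i$ is the Bockstein of $v_i$. The operator $\sigma$ satisfies the Leibniz rule on tensor products of $\MU$-modules, since $\eta=0$ in $\MU$. So $\sigma=\sum\pm u_i\beta_i$ on $\widetilde B=(B/I)[u_0,\dots,u_n]$.

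The operations $\beta_i$ on $B/I=\FF_p$ are $B$-linear, and are nonzero as such. The $B$-linear operations on $\FF_p$ are dual to $\pi_*(\FF_p\otimes_B\FF_p)=\cA_*\otimes_N\FF_p$, so they form the subalgebra $\cE(n)$ of the Steenrod algebra. In degree $2p^i-1$, this algebra is spanned by $Q_i$. Thus $\beta_i$ is a unit multiple of $Q_i$.

Finally, the maps $Q_i$ make $\H_*\FF_p=\cA_*$ a free $\cE(n)$-module, and their common kernel is $N$. The complex $\H_*\widetilde B=\cA_*[u_0,\dots,u_n]$ computes $\Ext_{\cE(n)}(\FF_p,\cA_*)=N$, which gives the last claim.
\end{proof}

\begin{theorem}\label{rigidity}
Let $Z$ be a connective $S^1$-spectrum such that $\H^\sigma(Z)\cong N$ as comodules. Then there are Tate equivalences $Z\to\widetilde B\leftarrow B$.
\end{theorem}
\begin{proof}
By Lemmas \ref{tate-criterion} and \ref{sigma-Btilde} and Recollection \ref{steenrod}, it suffices to construct an equivariant map $Z\to\widetilde B$ which is nonzero on $\H^\sigma$ in degree zero.

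Let $F=\map(Z,\widetilde B)$, an $\MU$-module with $S^1$-action. Then $\pi_*F=\H^{-*}(Z)[\![u_0,\dots,u_n]\!]$, and
$$\sigma_F=\pm\sigma_Z^*+\sum_iu_iQ_i.$$
Filter this complex by the powers of $(u_0,\dots,u_n)$. This filtration is complete, and the $E_1$-page of its spectral sequence is the complex $C$. By Proposition \ref{vanishing}, the $E_2$-page vanishes in odd degrees $\geq-1$. Successive approximation now gives two conclusions. First, the homology of $(\pi_*F,\sigma_F)$ vanishes in positive odd degrees. Second, since $\sigma_F$ has degree $1$, the cocycle in $C$ dual to $1\in N$ lifts to a $\sigma_F$-cycle $x\in\pi_0F$.

It remains to lift $x$ to $F^{hS^1}$. The skeleta of $\mathbf{C}P^\infty$ express $F^{hS^1}$ as the limit of a tower $F_s$, with $F_0=F$ and with layers $\Sigma^{-2s}F$. The boundary map between consecutive layers is $\sigma_F$. Thus $x$ lifts to $F_1$. For $s\geq2$, the obstruction to lifting a class from $F_{s-1}$ to $F_s$ is a $\sigma_F$-cycle in $\pi_{2s-1}F$. It is therefore a boundary. We can remove it by altering the class in $F_{s-1}$, without changing its image in $F_{s-2}$. This produces a compatible system of lifts, and hence the desired equivariant map.
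\end{proof}

\subsection{Aside: nonlinear maps between $\MU$-modules}

The maps produced by Theorem \ref{rigidity} need not be $\MU$-linear. We will nevertheless be able to study them modulo $I$, because this ideal is invariant. Call an $\MU$-module $Z$ \emph{$I_k$-regular} if $v_0,\dots,v_{k-1}$ is a regular sequence on $\pi_*Z$, and the $I_k$-adic filtration on $\pi_*Z$ is complete and separated in each degree.

\begin{lemma}\label{nakayama}
Fix $k\geq1$, and write $\overline Z=\pi_*Z/I_k$.
\begin{enumerate}
\item Every map of spectra $f:Z\to Z'$ between $\MU$-modules preserves the $I_k$-adic filtration on homotopy. In particular, it induces a map $\overline f:\overline Z\to\overline{Z'}$.
\item Whether $Z$ is $I_k$-regular depends only on its underlying spectrum.
\item Let $Z^\bullet$ be a sequence of maps of spectra between $I_k$-regular modules, such that $\pi_*Z^\bullet$ is a complex. If $\overline{Z^\bullet}$ is exact, so is $\pi_*Z^\bullet$. In particular, a map $f$ between $I_k$-regular modules is an equivalence if $\overline f$ is bijective.
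\end{enumerate}
\end{lemma}
\begin{proof}
List the monomials $v_0^{r_0}\cdots v_{k-1}^{r_{k-1}}$ as $m_0,m_1,\dots$, first by increasing $\sum r_i$ and then by decreasing $\sum ir_i$, with ties broken arbitrarily. Let $J_l=(m_l,m_{l+1},\dots)$. Every power of $I_k$ is one of these ideals. The standard congruence $\eta_R(v_i)\equiv v_i$ modulo $I_i$ implies that $\eta_R(m_l)\equiv m_l$ modulo $J_{l+1}\MU_*\MU$.

The map induced by $f$ factors as
$$\pi_*Z\xrightarrow{h}\MU_*Z\to\MU_*Z'\to\pi_*Z'.$$
The last two maps are left $\MU_*$-linear, and $h(my)=\eta_R(m)h(y)$. Therefore
\begin{equation}\label{triangular}
f(m_ly)\equiv m_lf(y)\pmod{J_{l+1}\pi_*Z'}.
\end{equation}
This proves (a), and shows that the completeness condition in (b) is intrinsic.

Next, we have $\MU_*Z=\MU_*\MU\otimes_{\MU_*}\pi_*Z$. By faithful flatness, the $v_i$ form a regular sequence on $\pi_*Z$ if and only if the $\eta_R(v_i)$ do so on $\MU_*Z$. By the congruence above, we may replace $\eta_R$ by $\eta_L$ here. The resulting condition depends only on the spectrum $Z$, which proves (b).

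For (c), regularity implies that multiplication by $m_l$ identifies $\overline Z$ with $J_l\pi_*Z/J_{l+1}\pi_*Z$. By \eqref{triangular}, the complex $\pi_*Z^\bullet$ thus has a complete filtration whose graded pieces are shifts of $\overline{Z^\bullet}$.
\end{proof}

\section{The circle action on $\THH$ relative to $X(p^n)$}

\subsection{Computation of $\TC^-$ and $\TP$}

Write
$$P=\prod_{a\geq1}\Sigma^{-2a}B\times\prod_{j\geq0}\Sigma^{2jp^n}B.$$

\begin{theorem}\label{main}
The following statements hold.
\begin{enumerate}
\item There is a Tate equivalence $g:B[B\Delta_n]\to\THH(R/X(p^n))$, where $S^1$ acts trivially on the source. It remains a Tate equivalence after tensoring with any bounded-below $S^1$-spectrum.
\item There is an equivalence $\TC^-(R/X(p^n))\simeq P[B\Delta_n]$.
\end{enumerate}
\end{theorem}

Tate constructions commute with products of connective spectra, so (a) gives the equivalences stated in the introduction.

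By Lemma \ref{sigma-M} and Theorem \ref{rigidity}, we already have equivalences
\begin{equation}\label{tate-M}
M^{tS^1}\simeq B^{tS^1}\simeq\prod_{k\in\Z}\Sigma^{2k}B,\qquad M^{t\Z/p}\simeq B^{t\Z/p}.
\end{equation}
We will identify $M^{hS^1}$ by mapping it to $M^{tS^1}$ in two ways. The canonical map detects the factors of $P$ in negative degrees, and a Frobenius detects the others.

\begin{lemma}\label{hM-regular}
The $\MU$-module $M^{hS^1}$ is $I$-regular. The quotient $\pi_*M^{hS^1}/I$ has a basis consisting of the classes $\hbar^a$ for $a\geq1$, and lifts of the classes $\theta^j$ for $j\geq0$.
\end{lemma}
\begin{proof}
For $k\leq n$, the spectrum $M/I_k$ is even, and hence so is $M^{hS^1}/I_k=(M/I_k)^{hS^1}$. Thus $v_0,\dots,v_{n-1}$ is a regular sequence. The $\hbar$-adic associated graded of $\pi_*(M/I_n)^{hS^1}$ is $\FF_p[\theta,\hbar]$. By Recollection \ref{hw}, $v_n$ acts with leading term $\hbar\theta$. It therefore acts injectively, and its cokernel has the stated basis.

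Each group $\pi_dM^{hS^1}=\lim_s\pi_d(M^{hS^1}/\hbar^s)$ is profinite, and the steps of its $I$-adic filtration are closed subgroups. Their intersection is zero, because each $M^{hS^1}/\hbar^s$ is bounded below and of finite type. Completeness follows by compactness.
\end{proof}

\begin{lemma}\label{frobenius}
There is an equivariant map $\Phi:M\to M^{t\Z/p}$, for the residual action on the target, such that $\Phi(\theta^j)$ has nonzero Hurewicz image for every $j\geq0$.
\end{lemma}
\begin{proof}
The cyclotomic Frobenius $\varphi:\THH(R)\to\THH(R)^{t\Z/p}$ makes $M^{t\Z/p}$ an equivariant $\THH(R)$-module. It is even by \eqref{tate-M}. Lemma \ref{extend} therefore gives an equivariant $\THH(R)$-linear map $\Phi$ with $\Phi(1)=1$. The same lemma gives an equivariant $\THH(R)$-linear map $\rho:M\to\THH(\FF_p)$ with $\rho(1)=1$.

The composite $\rho^{t\Z/p}\circ\Phi:M\to\THH(\FF_p)^{t\Z/p}$ sends $1$ to a unit. It is $\THH(R)$-linear, where $\THH(R)$ acts on the target through the Frobenius of $\THH(\FF_p)$. By Recollection \ref{ar}, it sends $\theta^j\in\H_*M$ to a unit multiple of $\varphi(\mu)^{jp^n}$. This is nonzero, because $\varphi(\mu)$ is invertible in the nonzero $\FF_p$-algebra $\THH(\FF_p)^{t\Z/p}$; see \cite[Corollary IV.4.13]{NS}.
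\end{proof}

\begin{prop}\label{hM}
There is an equivalence $M^{hS^1}\simeq P$.
\end{prop}
\begin{proof}
By \cite[Lemma II.4.2]{NS}, we have $(M^{t\Z/p})^{hS^1}\simeq M^{tS^1}$. Using \eqref{tate-M}, we obtain two maps
$$\mathrm{can},\ \Phi^{hS^1}:M^{hS^1}\to\prod_{k\in\Z}\Sigma^{2k}B.$$
Define $f:M^{hS^1}\to P$ by using the components of $\mathrm{can}$ for the factors $\Sigma^{-2a}B$, and those of $\Phi^{hS^1}$ for the factors $\Sigma^{2jp^n}B$.

The source and target of $f$ are $I$-regular. Modulo $I$, their homotopy groups are one-dimensional in degrees $-2a$ and $2jp^n$, and vanish otherwise. By Lemma \ref{nakayama}(c), it suffices to show that $\overline f$ is nonzero in each of these degrees. By Lemma \ref{nakayama}(a), the projection $M^{tS^1}\to\Sigma^{2k}B$ is an isomorphism modulo $I$ in degree $2k$. We therefore only need to check that $\mathrm{can}(\hbar^a)$ and $\Phi^{hS^1}(\theta^j)$ do not lie in $I\pi_*M^{tS^1}$.

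For the first class, this holds because $\pi_*M^{tS^1}/I=(\pi_*M^{hS^1}/I)[\hbar^{-1}]=\FF_p[\hbar^{\pm1}]$. The second class has nonzero Hurewicz image by Lemma \ref{frobenius}, whereas every element of $I\pi_*M^{tS^1}$ has zero Hurewicz image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (b) follows from Propositions \ref{splitting} and \ref{hM}.

For (a), consider the inclusion $B\to P\simeq M^{hS^1}$ of the factor in degree zero. It is adjoint to an equivariant map $g_0:B\to M$. The image of $1$ generates $\pi_0M^{hS^1}$ modulo $I$, so $g_0$ is nonzero on $\H_0$. By Lemma \ref{sigma-M} and Recollection \ref{steenrod}, it induces an isomorphism on $\H^\sigma$. The same is then true of
$$g=g_0[B\Delta_n]:B[B\Delta_n]\to M[B\Delta_n]\simeq\THH(R/X(p^n)).$$
Since $\sigma$ vanishes on the source, $\H_*g$ is injective. Its cokernel has no $\sigma$-homology, so it is a free $\Lambda(\sigma)$-module. It stays free after tensoring with $\H_*Y$, for any $S^1$-spectrum $Y$. Hence $g\otimes Y$ induces an isomorphism on $\H^\sigma$, and Lemma \ref{tate-criterion} applies when $Y$ is bounded below.
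\end{proof}

\begin{remark}
By Proposition \ref{splitting}, the theorem also holds relative to $X(m)$ for all $p^n\leq m\leq\infty$, with a different set of shifts. This includes $X(\infty)=\MU$. Taking $Y=\THH(A)$ for a connective $\E{1}$-ring $A$, we also obtain
$$\TP((R\otimes A)/X(p^n))\simeq(B\otimes\THH(A))^{tS^1}[B\Delta_n].$$
A graded version of this was proved on homotopy groups in \cite{Dev}, for $A$ a flat polynomial ring.
\end{remark}

\subsection{Nonexistence of module structures}

In this subsection, $B$ may be any $\E{1}$-$\MU$-algebra form of $\BP{n}$. It always carries the trivial action.

\begin{theorem}\label{no-module}
Let $Z$ be either $M$ or $\THH(R/X(p^n))$.
\begin{enumerate}
\item Let $g:B\to Z$ be an equivariant map which is nonzero on $\H_0$. Then $g(v^p)\neq0$ for every polynomial generator $v\in\pi_{2p^n-2}B$. Consequently, there is no equivariant $B$-module structure on $Z$ in which such a generator annihilates $1\in\pi_0Z$.
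\item The spectrum $M$ has no equivariant $B$-module structure. If $p=2$ and $n\leq3$, neither does $\THH(R/X(p^n))$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{splitting}, we have $\H_*Z=\H_*R\otimes V$. Here, the space of primitives $V$ is even and free over $\FF_p[\theta]$, and $\sigma(\tau_k\otimes y)=\theta^{p^{k-n}}y$ for $k\geq n$ and $y\in V$. Let $e:N\to V$ be the composite of $\H_*g$ with the augmentation of $\H_*R$. Since $\H_*g$ is a comodule map, it equals $(1\otimes e)\psi$.

Apply this to \eqref{coproduct} with $k=n+1$. We have $e(\tau_{n+1})=0$ by parity. The terms involving $\tau_i$ for $i<n$ vanish, because the result lies in $\H_*R\otimes V$. Thus
$$\H_*g(\tau_{n+1})=\tau_{n+1}\otimes e(1)+\tau_n\otimes e(\xi_1^{p^n}).$$
By equivariance, this class is killed by $\sigma$. It follows that
\begin{equation}\label{forced}
e(\xi_1^{p^n})=-\theta^{p-1}e(1)\neq0.
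\end{equation}

The Adams spectral sequences for $B$ and $Z$ collapse. Their $E_2$-pages are $\FF_p[a_0,\dots,a_n]$ and $\FF_p[a_0,\dots,a_{n-1}]\otimes V$, where $a_i$ detects $v_i$. The map induced by $g$ is the composite
$$\Ext_{\cA_*}(\FF_p,N)\to\Ext_{\cE(n-1)}(\FF_p,N)\xrightarrow{e}\Ext_{\cE(n-1)}(\FF_p,V),$$
in which the first map is multiplicative. Up to a unit, $a_n$ is the class of the extension $N\subseteq N\oplus\FF_p\tau_n$ of subcomodules of $\cA_*$. By \eqref{coproduct}, it restricts to $\sum_{i<n}a_i\xi_{n-i}^{p^i}$, up to units. Therefore
\begin{equation}\label{adams}
g(a_n)=\sum_{i<n}a_i\otimes e(\xi_{n-i}^{p^i}),\qquad g(a_n^p)=\sum_{i<n}a_i^p\otimes e(\xi_{n-i}^{p^{i+1}}),
\end{equation}
again up to units. By \eqref{forced}, the coefficient of $a_{n-1}^p$ in $g(a_n^p)$ is nonzero. Every generator $v$ is detected by a unit multiple of $a_n$, so $g(v^p)\neq0$. An equivariant module structure gives a map $g$ by acting on the unit, which is a homotopy fixed point. This proves (a).

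For (b), suppose that $Z$ is an equivariant $B$-module, and that $V$ vanishes in degree $2(p^n-p^{n-1})$. Then $e(\xi_1^{p^{n-1}})=0$. The Adams filtration on $\pi_*Z$ is its $I_n$-adic filtration as a $\pi_*R$-module. So \eqref{adams} gives
$$v_n\cdot1\in(I_{n-1}+I_n^2)\pi_*Z.$$
The action of $v_n\in\pi_*B$ raises Adams filtration, and it preserves $I_{n-1}\pi_*Z$ by Lemma \ref{nakayama}(a). Hence $v_n^p\cdot1\in(I_{n-1}+I_n^{p+1})\pi_*Z$. This contradicts the nonvanishing of the coefficient of $a_{n-1}^p$.

It remains to check the hypothesis on $V$. For $M$, we have $V=\FF_p[\theta]$ with $|\theta|=2p^n$, so it holds. For $\THH(R/X(2^n))$ with $n\leq3$, it holds because none of $1$, $2$, and $4$ is a sum of integers from $\{3,5,6,7\}$.
\end{proof}

\begin{remark}
The formula for $\pi_*\TC^-(R/X(p^n))$ in \cite[Theorem 2.2.4(a)]{Dev} has $v_n=\theta\hbar$, modulo decomposables. Any equivariant $B$-module structure inducing this relation would have $v_n\cdot1=0$ in $\pi_*\THH(R/X(p^n))$, for some choice of $v_n$. Part (a) rules this out at every prime and every positive height.
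\end{remark}

\section{Applications}

\subsection{Tate blueshift for $\BP{n}$}

\begin{theorem}\label{blueshift}
There is an equivalence of spectra $B^{t\Z/p}\simeq\prod_{k\in\Z}\Sigma^{2k}R$.
\end{theorem}
\begin{proof}
We first use the standard $\MU$-module structure on $Y=B^{t\Z/p}$. For $k\leq n$, the $p$-series $[p](\hbar)$ is a nonzero element of the domain $(\pi_*B/I_k)(\!(\hbar)\!)$. Hence $Y/I_k=(B/I_k)^{t\Z/p}$ is even, and $v_0,\dots,v_{n-1}$ is a regular sequence on $\pi_*Y$. Each even homotopy group of $Y$ is a cyclic module over the complete Noetherian local ring $\pi_0B^{tS^1}$, so the $I_n$-adic filtration is complete and separated. Thus $Y$ is $I_n$-regular. Modulo $I_n$, the series $[p](\hbar)$ is a unit multiple of $v_n\hbar^{p^n}$. Therefore $\pi_*Y/I_n=\FF_p[\hbar^{\pm1}]$.

By \eqref{tate-M}, we have $Y\simeq M^{t\Z/p}$. This spectrum is an $R$-module via
$$R\to\THH(R)\xrightarrow{\varphi}\THH(R)^{t\Z/p},$$
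which gives $Y$ a second $\MU$-module structure. By Lemma \ref{nakayama}(a) and (b), $Y$ is also $I_n$-regular for this structure, and $\pi_*Y/I_n$ is unchanged. Lifting a basis gives an $R$-linear map $\bigoplus_{k\in\Z}\Sigma^{2k}R\to Y$ which is an equivalence modulo $I_n$. Since $Y$ is $I_n$-complete, it is the $I_n$-completion of this sum. The same is true of $\prod_{k\in\Z}\Sigma^{2k}R$.
\end{proof}

\subsection{A finite filtration on $\TC(\BP{n-1})$}

\begin{theorem}\label{tc}
The spectrum $\TC(R)$ has a finite filtration with $2^{n+1}+n2^{n-1}(p-1)$ graded pieces, each of which is a shift of $B$. The spectrum $K(R)$ lies in the thick subcategory generated by $B$.
\end{theorem}

We will resolve $\TC(R)$ by infinite products of shifts of $B$, and then cancel all but finitely many factors. Call a spectrum \emph{pro-free} if it is equivalent to the $I$-completion of a direct sum of even shifts of $B$. Such a spectrum $Z$ is $I$-regular, and we write $\overline Z=\pi_*Z/I$. By lifting bases, we see that every product of even shifts of $B$ is pro-free. In the same way, every direct sum decomposition of $\overline Z$ lifts to a decomposition of $Z$ into pro-free spectra.

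\begin{lemma}\label{cancel}
Let $X=F^0\leftarrow F^1\leftarrow\cdots$ be a complete filtration with $F^s/F^{s+1}=\Sigma^{-s}Z^s$, where each $Z^s$ is pro-free. Suppose that the cohomology of the complex $\overline{Z^\bullet}$ has finite total dimension $c$. Then $X$ has a finite filtration with $c$ graded pieces, each of which is a shift of $B$.
\end{lemma}
\begin{proof}
Let $d:Z^0\to Z^1$ be the first boundary map. Choose a pro-free decomposition $Z^0=Z'\oplus Z''$ with $\overline{Z'}=\ker\overline d$. Then $Z'$ is a finite sum of shifts of $B$, indexed by a basis of $\H^0(\overline{Z^\bullet})$. Choose a pro-free summand $Y$ of $Z^1$ such that $\overline Y$ is complementary to the image of $\overline d$. By Lemma \ref{nakayama}(c), the map $Z''\oplus Y\to Z^1$ is an equivalence. Hence the cofiber of $Z''\to Z^1$ is $Y$.

Let $X'$ be the fiber of $X\to Z^0\to Z'$. Then $X'/F^2\simeq\Sigma^{-1}Y$. So $\Sigma X'\leftarrow\Sigma F^2\leftarrow\Sigma F^3\leftarrow\cdots$ is a filtration of the same kind, with associated complex
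$$\mathrm{coker}(\overline d)\to\overline{Z^2}\to\overline{Z^3}\to\cdots.$$
The cohomology of this complex is $\H^{\geq1}(\overline{Z^\bullet})$, shifted down by one. After finitely many steps, we have removed $c$ shifts of $B$, and the remaining complex is exact modulo $I$. By Lemma \ref{nakayama}(c), it is exact on homotopy. The remaining spectrum thus has a complete filtration whose spectral sequence vanishes at $E_2$, so it is zero.
\end{proof}

\begin{recall}\label{syntomic}
Let $\MW$ be the Thom spectrum of the infinite loop map $\Omega^\infty\Sigma^2\MU\to\mathrm{BU}$. Its homology is polynomial of finite type on even generators \cite{Wil}, and surjects onto $\H_*\MU$. By \cite{HRW}, the augmentation $\THH(\MW)\to\MW$ can be made a map of cyclotomic $\E{\infty}$-rings. Therefore
$$Y^\bullet=\THH(R/\MW^{\otimes\bullet+1})$$
is a cosimplicial cyclotomic spectrum. The totalizations of $(Y^\bullet)^{hS^1}$ and $(Y^\bullet)^{tS^1}$ are $\TC^-(R)$ and $\TP(R)$. By the descent results of \cite{HRW}, applied to $\THH(\MU)\to\THH(\MU/\MW)$, their motivic filtrations are the totalizations of the double-speed Postnikov filtrations. The syntomic cohomology of $R$ is thus the cohomology of the total complex of
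\begin{equation}\label{syn}
\varphi-\mathrm{can}:\pi_*(Y^\bullet)^{hS^1}\to\pi_*(Y^\bullet)^{tS^1}.
\end{equation}
Angelini-Knoll \cite[Theorem B]{AK} proves that the mod $I_n$ syntomic cohomology of $R$ is a free $\FF_p[v_n]$-module of rank $2^{n+1}+n2^{n-1}(p-1)$. This number is therefore the total dimension of the mod $I$ syntomic cohomology.
\end{recall}

\begin{proof}[Proof of Theorem \ref{tc}]
By Proposition \ref{splitting}, each $Y^s$ is equivariantly a product of nonnegative even shifts of $M$. By Proposition \ref{hM} and \eqref{tate-M}, both $(Y^s)^{hS^1}$ and $(Y^s)^{tS^1}$ are pro-free.

Filter $\TC^-(R)$ and $\TP(R)$ using the partial totalizations of the underlying semicosimplicial spectra, and shift the filtration on $\TP(R)$ by one. The map $\varphi-\mathrm{can}$ is then null on associated graded spectra. Its fiber $\TC(R)$ therefore has a complete filtration with graded pieces $\Sigma^{-s}Z^s$, where
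$$Z^s=(Y^s)^{hS^1}\oplus(Y^{s-1})^{tS^1}$$
and $Y^{-1}=0$. The complex $\pi_*Z^\bullet$ is the total complex of \eqref{syn}. Its terms are $I$-regular, so $\overline{Z^\bullet}$ computes the mod $I$ syntomic cohomology. The first claim now follows from Lemma \ref{cancel} and Recollection \ref{syntomic}.

Since $R$ is connective with $\pi_0R=\Z_p$, there is a cofiber sequence $K(R)\to\TC(R)\to\Sigma^{-1}\Z_p$ by \cite{DGM,HM}. The second claim follows, because $\Z_p=B/(v_1,\dots,v_n)$.
\end{proof}

\end{document}
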